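\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,hyperref}
\usepackage[noend]{algpseudocode}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cube}{\{0,1\}^d}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Dsc}{\mathcal{D}_{\mathrm{scat}}}
\newcommand{\Dcl}{\mathcal{D}_{\mathrm{clus}}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\own}{\mathrm{own}}
\newcommand{\ns}{\mathrm{ns}}
\newcommand{\one}{\mathbf{1}}

\title{Exponential Lower Bounds for Adaptive Tolerant Testing of Monotonicity}
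\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that tolerant monotonicity testing of functions $f\colon\cube\to\{0,1\}$ requires $2^{\Omega(d^{1/4})}$ queries, even for adaptive algorithms. The bound holds for distinguishing distance at most $\eps_1$ from distance at least $\eps_2$, for all constants $0<\eps_1<\eps_2<1/2$. (Exponential bounds were known for nonadaptive algorithms, by Pallavoor, Raskhodnikova, and Waingarten (SODA 2020) and Chen, De, Li, Nadimpalli, and Servedio (SODA 2024). The best published adaptive bound was about $\sqrt d$.) We also show that approximating the distance to monotonicity within a factor of $d^{1/3-\tau}$ requires $2^{\Omega(d^\tau)}$ adaptive queries, and that tolerant testing of real-valued functions with a constant gap requires $2^{\Omega(d^{1/3})}$ adaptive queries.

We complement these bounds with a nonadaptive, polynomial-query tester for functions with image size $r$. It distinguishes distance $\eps$ from distance $\eps/\widetilde O(d^{1/4}\sqrt{r/\eps})$. For Boolean functions and constant $\eps$, this improves the known ratio of $\widetilde O(\sqrt d)$ to $\widetilde O(d^{1/4})$. When $r/\eps\le d^{1/6}$ and $\eps$ is below an absolute constant, our lower bound shows that the ratio is optimal up to logarithmic factors among all polynomial-query algorithms.
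\end{abstract}

\section{Introduction}\label{sec:intro}

We study how well the distance from a function on the hypercube $\cube$ to the nearest monotone function can be estimated with few queries. Deciding whether this distance is zero or large is the monotonicity testing problem of Goldreich et al.~\cite{GGLRS00}. For Boolean functions, its query complexity is now known to be about $\sqrt d$~\cite{KMS18,CCCPS25}. The task of deciding whether the distance is small or large, called tolerant testing~\cite{PRR06}, is much less understood. Pallavoor, Raskhodnikova, and Waingarten~\cite{PRW22} approximated the distance within a factor of $O(\sqrt{d\log d})$ using polynomially many queries, and Black, Kalemaj, and Raskhodnikova~\cite{BKR20} obtained the same factor for real-valued functions. The exponential lower bounds for this problem~\cite{PRW22,CDLNS24} concern only \emph{nonadaptive} algorithms, which choose all queries before seeing any answers. They leave room for an adaptive algorithm that makes $\mathrm{poly}(d)$ queries and estimates the distance to within $\pm 0.01$.

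We show that no such algorithm exists. Adaptive algorithms need exponentially many queries even to tell distance $0.01$ from distance $0.49$. Our hard functions make no attempt to hide violations of monotonicity. They hide whether the violations share their endpoints, and hence whether a few changes can repair all of them.

We also locate the point at which the problem becomes hard. For Boolean functions and constant $\eps_2$, polynomially many queries suffice to tolerate distance about $d^{-1/4}$, and they do not suffice to tolerate more.

\subsection{Lower Bounds for Adaptive Algorithms}\label{sec:intro-lower}

For $x,y\in\cube$, write $x\preceq y$ if $x_i\le y_i$ for all $i\in[d]$. We write $x_A$ for the restriction of $x$ to $A\subseteq[d]$, and $|x|$ for the \emph{weight} of $x$, that is, its number of ones. A \emph{violation} of $f\colon\cube\to\RR$ is a pair $x\preceq y$ with $f(x)>f(y)$, and $f$ is \emph{monotone} if it has no violations. Let $\eps(f)$ be the least fraction of points on which $f$ differs from a monotone function. By rounding, a closest monotone function can be chosen to take values in the image of $f$.

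An \emph{$(\eps_1,\eps_2)$-tolerant tester} has oracle access to $f$. With probability at least $2/3$, it must accept if $\eps(f)\le\eps_1$ and reject if $\eps(f)\ge\eps_2$. All our lower bounds allow adaptive queries and 2-sided error. The following is our main theorem.

\begin{theorem}[Adaptive Lower Bound]\label{thm:main}
For every constant $\eps_2\in(0,1/2)$, there is a constant $c>0$ such that, for all $\eps_1\in(0,\eps_2)$, every $(\eps_1,\eps_2)$-tolerant tester for monotonicity of functions $f\colon\cube\to\{0,1\}$ makes $\Omega\big(2^{c\,\eps_1 d^{1/4}}\big)$ queries. In particular, $2^{\Omega(d^{1/4})}$ queries are needed for all constants $0<\eps_1<\eps_2<1/2$.
\end{theorem}

Here $\eps_1$ may depend on $d$. Recall that $\eps(f)\le 1/2$ for every Boolean function. Thus, with $2^{o(d^{1/4})}$ queries, one cannot distinguish distance $o(1)$ from nearly the largest possible distance.

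The bound gets stronger as the distance parameter decreases or the image of the function grows. For image size $r$ and distance parameter $\eps$, define
\[
\rho=\rho(d,r,\eps)=d^{1/4}\sqrt{r/\eps}.
\]

\begin{theorem}[Lower Bound for All Image Sizes]\label{thm:general}
There are constants $c,C>0$ such that the following holds for all sufficiently large $d$, all integers $r\ge2$ and $s\ge1$, and all $\eps\in[d^{-1/6},c]$. If
\[
\frac{C s\,\eps}{\min(\rho,\,d^{1/3})}\le\eps_1<\eps,
\]
then every $(\eps_1,\eps)$-tolerant tester for monotonicity of functions $f\colon\cube\to\{0,\dots,r-1\}$ makes at least $c\cdot2^{s/2}$ queries.
\end{theorem}

As in~\cite{PRW22,BKR20}, a \emph{$b$-approximation algorithm} receives a parameter $\alpha$ and a function with $\eps(f)\ge\alpha$. With probability at least $2/3$, its output lies in $[\eps(f),\,b\cdot\eps(f)]$.

\begin{corollary}\label{cor:approx}
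\begin{enumerate}
\item For every constant $\tau\in(0,1/3)$, every $d^{1/3-\tau}$-approximation algorithm for the distance to monotonicity of Boolean functions makes $2^{\Omega(d^\tau)}$ queries when $\alpha=1/d$.
\item For all sufficiently small constants $0<\eps_1<\eps_2$, every $(\eps_1,\eps_2)$-tolerant tester for monotonicity of real-valued functions makes $2^{\Omega(d^{1/3})}$ queries.
\end{enumerate}
\end{corollary}

\paragraph{Scattered and clustered formulas.}
Our Boolean functions are disjunctions of \emph{gadgets}. A gadget consists of two disjoint sets $T,A\subseteq[d]$ of size $w\approx\sqrt d$. It splits the subcube $x_T=1^w$ into a lower part, where $|x_A|$ is at most a threshold $h\approx w/2$, and an upper part. The gadget outputs 1 only on its lower part. We can make the disjunction monotone by changing it to 1 on all upper parts, so its distance to monotonicity depends on how much the upper parts overlap.

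If the gadgets are drawn independently, the upper parts overlap little and the function is far from monotone. In our second distribution, the gadgets come in exponentially large clusters, and all gadgets in a cluster have the same set $B=T\cup A$. The number of $w$-subsets of $B$ on which $x$ is all ones at least doubles with each additional one in $x_B$. We choose the cluster size so that, at the threshold $|x_B|=w+h$, a point lies in $2^{-s}$ subcubes of the cluster on average. An algorithm that has found one gadget is then unlikely to ever find another gadget of the same cluster. Yet $2s$ levels higher, a point lies in at least $2^s$ subcubes of the cluster on average. Each upper part is spread over about $\sqrt w$ levels, so the union of the upper parts shrinks to measure $O(s/\sqrt w)$. All of this overlap occurs where the gadgets output 0, and so queries do not reveal it.

The construction builds on Talagrand's random DNF~\cite{Tal96}, which Belovs and Blais~\cite{BB16} brought to monotonicity testing. The sets $A$ play the role of the ``action variables'' of~\cite{PRW22}. Chen et al.~\cite{CDLNS24} combined these two ingredients, with the same sizes of $T$ and $A$ as ours. In~\cite{PRW22,CDLNS24}, all terms share one set of action variables, and nonadaptivity is what keeps that set secret. Our analysis, like those in~\cite{CWX17,CCCPS25}, uses an oracle that reveals more than the function value. It discloses both $T$ and $A$ for every gadget that the algorithm encounters. The new idea is the clustering.

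We analyze the two distributions in Section~\ref{sec:distributions}. We derive Theorem~\ref{thm:main} in Section~\ref{sec:boolean}, and Theorem~\ref{thm:general} and Corollary~\ref{cor:approx} in Section~\ref{sec:general}.

\subsection{A Tester with Nearly Optimal Tolerance}\label{sec:intro-upper}

The tolerant testers of~\cite{PRW22,BKR20} need $\eps_2/\eps_1=\Omega(\sqrt{d\log d})$. We show that a ratio of about $\rho$ suffices, which is better whenever $r/\eps_2$ is substantially smaller than $\sqrt d$.

\begin{theorem}[Tolerant Tester]\label{thm:tester}
There is a constant $c>0$ such that, for all $d,r\ge2$ and $\eps\in(0,1)$, there is a nonadaptive $(\eps_1,\eps)$-tolerant tester for monotonicity of functions $f\colon\cube\to\RR$ with image size at most $r$ that makes $\mathrm{poly}(d,1/\eps)$ queries, where
\[
\eps_1=\frac{c\,\eps}{\rho\,\log^2(dr/\eps)}.
\]
\end{theorem}

Suppose $r/\eps\le d^{1/6}$, so that $\rho\le d^{1/3}$, and $\eps$ is below the constant in Theorem~\ref{thm:general}. Taking $s=\lceil\log^2d\rceil$ in that theorem shows that the largest $\eps_1$ that can be tolerated with polynomially many queries is $\eps/\rho$, up to a factor polylogarithmic in $d$. By Theorem~\ref{thm:main}, the same is true for Boolean functions and every constant $\eps<1/2$. Pallavoor et al.~\cite{PRW22} asked whether adaptivity helps to approximate the distance to monotonicity. In these ranges, it can improve the tolerance by at most a polylogarithmic factor.

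The tester, given in Section~\ref{sec:tester}, smooths $f$ with noise and then measures the violations along edges. Its analysis rests on the isoperimetric inequality for real-valued functions of~\cite{BKR20}.

\subsection{Other Prior Work and Open Questions}\label{sec:prior}

Fattal and Ron~\cite{FR10} gave an $O(d\log r)$-approximation algorithm for the distance to monotonicity on the hypercube. For nonadaptive algorithms, Pallavoor et al.~\cite{PRW22} showed that a $d^{1/2-\tau}$-approximation requires $2^{d^\tau}$ queries. Chen et al.~\cite{CDLNS24} proved a nonadaptive bound of $2^{\Omega(d^{1/4}/\sqrt\eps)}$ for every $\eps\ge d^{-1/2}$ and certain $\eps_1,\eps_2=\Theta(\eps)$ with gap $\Theta(\eps)$. For $d^{-1/6}\le\eps\le c$, Theorem~\ref{thm:general} gives the same bound for adaptive algorithms and every constant ratio $\eps_2/\eps_1$. The best published adaptive lower bound that we know of is inherited from standard testing~\cite{BB16,CWX17,CCCPS25} and is about $\sqrt d$.

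Agnostic learning yields a $2^{\widetilde O(\sqrt d)}$-query tolerant tester for Boolean functions when the gap is constant (see~\cite{CDLNS24}). Lange, Rubinfeld, and Vasilyan~\cite{LRV22} studied local correctors, which provide query access to a monotone function near $f$. Evaluating a corrector at a constant number of random points gives a tolerant tester. Hence, by Theorem~\ref{thm:main}, a corrector whose output is within distance $O(\eps(f))+0.1$ of $f$ needs $2^{\Omega(d^{1/4})}$ queries per evaluation.

Our bounds do not match when $r/\eps$ is much larger than $d^{1/6}$. In particular, the best approximation factor achievable with $\mathrm{poly}(d,1/\alpha)$ adaptive queries lies between $d^{1/3-o(1)}$ and $O(\sqrt{d\log d})$, and we leave the exponent open.

\section{Scattered and Clustered Formulas}\label{sec:distributions}

This section develops the tool behind both lower bounds, Lemma~\ref{lem:criterion}. We define the two distributions in Section~\ref{sec:definition}, show in Section~\ref{sec:indist} that they are hard to tell apart, and show in Section~\ref{sec:close} that clustered functions are close to monotone. Throughout Sections~\ref{sec:distributions}--\ref{sec:general}, the dimension $d$ is sufficiently large.

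\subsection{The Two Distributions}\label{sec:definition}

The construction has the following parameters:
\begin{itemize}
\item integers $w,h,s$ with $d^{1/3}\le w\le d^{2/3}/64$, $\ 0\le h<w$, and $s\ge1$;
\item consecutive disjoint intervals of integers $W_1,\dots,W_k$, in increasing order, all contained in $[d/2-K\sqrt d,\ d/2+K\sqrt d]$ for a constant $K$;
\item rates $\kappa_1,\dots,\kappa_k>0$.
\end{itemize}
\emph{Band $j$} is the set of points with weight in $W_j$. Let $\mu$ be the fraction of points that lie in some band.

\begin{definition}[Pools and Gadgets]
A \emph{pool} is a pair $(j,B)$, where $j\in[k]$ and $B\subseteq[d]$ has size $2w$. A \emph{gadget} of this pool is a triple $\gamma=(j,B,T)$, where $T\subseteq B$ has size $w$. We write $A=B\setminus T$. A point $x$ \emph{satisfies} $\gamma$ if $x$ is in band $j$ and $x_T=1^w$. The gadget \emph{fires} at $x$ if, in addition, $|x_A|\le h$.
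\end{definition}

A multiset $\cG$ of gadgets defines the function $f=f_\cG\colon\cube\to\{0,\dots,k\}$ given by
\[
f(x)=\begin{cases}
0&\text{if $|x|<\min W_1$},\\
j-1&\text{if $x$ is in band $j$ and no gadget in $\cG$ fires at $x$},\\
j&\text{if $x$ is in band $j$ and some gadget in $\cG$ fires at $x$},\\
k&\text{if $|x|>\max W_k$}.
\end{cases}
\]
Define $f^\uparrow$ in the same way, with ``is satisfied by'' in place of ``fires at''. The function $f^\uparrow$ is monotone within each band, and its values on band $j$ lie in $\{j-1,j\}$. Hence it is monotone. In particular, $\eps(f)\le\mu$.

Let $\Poi(\kappa)$ denote the Poisson distribution with mean $\kappa$, and set
\[
\beta=2^{-s}\Big/\binom{w+h}{w}.
\]

\begin{definition}[Scattered and Clustered Distributions]
All random choices below are independent.
\begin{enumerate}
\item Under $\Dsc$, each gadget $(j,B,T)$ appears in $\cG$ with multiplicity $\Poi(\kappa_j)$.
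\item Under $\Dcl$, each pool $(j,B)$ generates $\Poi(\kappa_j/\beta)$ \emph{clusters}. A cluster contains each gadget of its pool with multiplicity $\Poi(\beta)$. The multiset $\cG$ is the union of all clusters, with multiplicities added.
\end{enumerate}
\end{definition}

Under both distributions, the expected number of members of $\cG$ satisfied by a point $x$ in band $j$ is
\[
\lambda(x)=\kappa_j\binom{|x|}{w}\binom{d-w}{w}.
\]
Let $\lambda$ be an upper bound on $\lambda(x)$ over all bands. The next lemma reduces our task to showing that scattered functions are far from monotone. Note that $\Dsc$ does not depend on $s$.

\begin{lemma}[Lower Bound Criterion]\label{lem:criterion}
Let $\eta\in(0,1/2]$. Suppose that $\Pr_{\Dsc}[\eps(f)\ge\eps_2]\ge\eta$ and
\[
\frac{40\mu\lambda s}{\eta\sqrt w}\le\eps_1<\eps_2 .
\]
Then every $(\eps_1,\eps_2)$-tolerant tester for functions $f\colon\cube\to\{0,\dots,k\}$ makes $\Omega\big(\sqrt{\eta2^s/\lambda}\,/\log(1/\eta)\big)$ queries.
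\end{lemma}

We need one standard estimate. For a point $x$ in a band, let $H_x$ be the value of $|x_A|$ for a gadget chosen uniformly among all gadgets that $x$ satisfies.

\begin{fact}\label{fact:hyper}
For all $x$ in the bands, (a) $\Pr[H_x=a]\le5/\sqrt w$ for all $a$, and (b) $\Pr[w/2-2\sqrt w\le H_x<w/2]\ge1/3$.
\end{fact}

\begin{proof}
Given $T$, the set $A$ is a uniform $w$-subset of $d-w$ coordinates, of which $|x|-w$ are ones. So $H_x$ is hypergeometric. With $\pi=\frac{|x|-w}{d-w}=\frac12+o(1)$, its variance is $\sigma^2=w\pi(1-\pi)\frac{d-2w}{d-w-1}=(\frac14+o(1))w$. Since $w\le d^{2/3}/64$, its mean $w\pi$ satisfies
\[
\Big|w\pi-\frac w2\Big|\le\frac{w(K\sqrt d+w/2)}{d-w}\le\frac{\sqrt w}{500}.
\]
A hypergeometric variable is distributed as a sum of independent Bernoulli variables~\cite{VM82}. By the Berry--Esseen theorem, the distribution function of $H_x$ is therefore within $1/\sigma$ of that of a normal variable with the same mean and variance. Thus every value has probability at most $2/\sigma$, which gives (a). The probability in (b) is at least the standard normal measure of $[-3,-0.01]$, minus $o(1)$.
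\end{proof}

\subsection{Indistinguishability by Adaptive Algorithms}\label{sec:indist}

\begin{lemma}\label{lem:indist}
For every algorithm that makes at most $q$ queries to $f_\cG$, the acceptance probabilities under $\Dsc$ and $\Dcl$ differ by at most $\lambda q^22^{-s}$.
\end{lemma}

\begin{proof}
By averaging, we may assume that the algorithm is deterministic. We give it a stronger oracle. On query $x$, the oracle returns the multiplicity in $\cG$ of every gadget that fires at $x$. This determines $f_\cG(x)$.

Fix a possible transcript of the algorithm. Let $F$ be the set of all gadgets that fire at one or more of its queries, whether or not they appear in $\cG$. The transcript specifies a multiplicity $n_\gamma$ for each $\gamma\in F$. The algorithm produces this transcript if and only if $\cG$ has these multiplicities on $F$. We compare the probabilities of this event under the two distributions.

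Under both distributions, different pools are independent. Consider a pool $(j,B)$. Let $F'$ be the set of its gadgets that are in $F$, and write $\kappa=\kappa_j$. If a gadget of this pool fires at $x$, then $|x_B|\le w+h$. So at most $\binom{w+h}{w}$ gadgets of the pool fire at any one point, and
\begin{equation}\label{eq:sparse}
\beta|F'|\le q2^{-s}.
\end{equation}
Under $\Dsc$, the specified multiplicities on $F'$ have probability
\begin{equation}\label{eq:scat}
e^{-\kappa|F'|}\prod_{\gamma\in F'}\frac{\kappa^{n_\gamma}}{n_\gamma!}.
\end{equation}

Under $\Dcl$, classify the clusters of the pool by their members in $F'$, counted with multiplicity. A cluster has \emph{type $\gamma$} if it has exactly one such member and that member is $\gamma$. It is \emph{crowded} if it has two or more. By Poisson thinning, the numbers of clusters of each type and the number of crowded clusters are independent Poisson variables. The mean for type $\gamma$ is $(\kappa/\beta)\cdot\beta e^{-\beta|F'|}$. The sum of all these means, including that for crowded clusters, is $(\kappa/\beta)(1-e^{-\beta|F'|})\le\kappa|F'|$. The specified multiplicities occur if there are $n_\gamma$ clusters of each type $\gamma$ and no crowded clusters. This has probability at least
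\begin{equation}\label{eq:clus}
e^{-\kappa|F'|}\prod_{\gamma\in F'}\frac{(\kappa e^{-\beta|F'|})^{n_\gamma}}{n_\gamma!}.
\end{equation}
Let $m=\sum_{\gamma\in F}n_\gamma$. Comparing \eqref{eq:scat} with \eqref{eq:clus}, using \eqref{eq:sparse}, and multiplying over the pools, we get
\[
\Pr_{\Dcl}[\text{transcript}]\ \ge\ e^{-mq2^{-s}}\Pr_{\Dsc}[\text{transcript}]\ \ge\ (1-mq2^{-s})\Pr_{\Dsc}[\text{transcript}].
\]
So the total variation distance between the two distributions on transcripts is at most $q2^{-s}\,\EX_{\Dsc}[m]$. Under $\Dsc$, conditioned on any partial transcript, the multiplicities not yet revealed keep their original distribution. Each query therefore increases $m$ by at most $\lambda$ in expectation, and $\EX_{\Dsc}[m]\le\lambda q$.
\end{proof}

\subsection{Clustered Functions Are Close to Monotone}\label{sec:close}

\begin{lemma}\label{lem:close}
$\EX_{\Dcl}[\eps(f)]\le10\mu\lambda s/\sqrt w$.
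\end{lemma}

\begin{proof}
Since $f^\uparrow$ is monotone and agrees with $f$ outside the bands, it suffices to show that $\Pr[f(x)\ne f^\uparrow(x)]\le10\lambda s/\sqrt w$ for every $x$ in a band, say band $j$.

If $f(x)\neq f^\uparrow(x)$, then some cluster contains a gadget that $x$ satisfies but that does not fire at $x$. The pool $(j,B)$ of this cluster has $|x_B|=w+a$ for some $a$ with $h<a\le w$. Let $P_a$ be the number of pools $(j,B)$ with $|x_B|=w+a$. Each of them has $\binom{w+a}{w}$ gadgets satisfied by $x$, so
\[
\kappa_jP_a\binom{w+a}{w}=\lambda(x)\Pr[H_x=a].
\]
A cluster of such a pool contains a gadget satisfied by $x$ with probability at most $\min\big(1,\beta\binom{w+a}{w}\big)$. We bound the probability of disagreement by the expected number of offending \emph{clusters}:
\begin{align*}
\Pr[f(x)\ne f^\uparrow(x)]
&\le\sum_{a=h+1}^{w}P_a\cdot\frac{\kappa_j}{\beta}\cdot\min\Big(1,\beta\binom{w+a}{w}\Big)\\
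&=\lambda(x)\sum_{a=h+1}^w\Pr[H_x=a]\cdot\min\bigg(1,\frac1{\beta\binom{w+a}{w}}\bigg).
\end{align*}
For $1\le a\le w$, we have $\binom{w+a}{w}\big/\binom{w+a-1}{w}=\frac{w+a}{a}\ge2$. Hence $\beta\binom{w+a}{w}\ge2^{a-h-s}$ for all $a$ in the sum. By Fact~\ref{fact:hyper}(a), the probability is at most
\[
\frac{5\lambda}{\sqrt w}\sum_{i\ge1}\min(1,2^{s-i})=\frac{5\lambda(s+1)}{\sqrt w}\le\frac{10\lambda s}{\sqrt w}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:criterion}]
By Lemma~\ref{lem:close} and Markov's inequality, $\Pr_{\Dcl}[\eps(f)>\eps_1]\le\eta/4$. Repeat the tester $O(\log(1/\eta))$ times to reduce its error probability to $\eta/8$, and let $q$ be the total number of queries. The resulting algorithm rejects with probability at least $7\eta/8$ under $\Dsc$ and at most $3\eta/8$ under $\Dcl$. Lemma~\ref{lem:indist} gives $\lambda q^22^{-s}\ge\eta/2$.
\end{proof}

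\section{Boolean Functions: Proof of Theorem~\ref{thm:main}}\label{sec:boolean}

We now choose parameters for which scattered functions are at distance nearly $1/2$ from monotone. Each gadget will fire on only a small fraction $p$ of its subcube, at the bottom. A monotone function is no more likely to be 1 there than on the whole subcube. Since the subcubes cover the hypercube almost uniformly, no monotone function can have a noticeable positive correlation with $f$.

\subsection{Choice of Parameters}

Let $\delta=(1/2-\eps_2)/4$ and $p_0=\delta^2/450$. We use a single band ($k=1$), consisting of all points with $\big||x|-d/2\big|\le K\sqrt d$, where the constant $K$ is chosen so that $\mu\ge1-\delta$. Let $w=\lfloor c'\sqrt d\rfloor$, where the constant $c'\in(0,1)$ satisfies $e^{4c'^2}-1\le p_0^3$. Let $h$ be the least integer for which
\[
p:=\Pr[\mathrm{Bin}(w,1/2)\le h]\ge p_0 .
\]
Then $p\le2p_0$ for large $d$, so $15\sqrt p\le\delta$. Let $\nu=\ln2$. Choose $\kappa_1$ so that the expected size of $\cG$ is $\Lambda=2^w\nu/p$. For every $x$ in the band,
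\[
\lambda(x)=\Lambda\binom{|x|}{w}\Big/\binom dw\le\Lambda\Big(\frac{|x|}d\Big)^w\le\frac\nu p\Big(1+\frac{2K}{\sqrt d}\Big)^w\le\frac{e^{2K}}{p_0}=:\lambda .
\]

\subsection{Scattered Functions Are Nearly $1/2$-Far from Monotone}

\begin{lemma}\label{lem:half}
With the parameters above, $\EX_{\Dsc}[\eps(f)]\ge1/2-2\delta$.
\end{lemma}

In this subsection, we drop the band condition from the definitions of ``satisfies'' and ``fires'', and we treat repeated members of $\cG$ as distinct. Two members \emph{overlap} if their sets $B$ intersect. For $x\in\cube$, define
\begin{itemize}
\item $M(x)$, the number of members of $\cG$ that $x$ satisfies;
\item $N(x)$, the number of members of $\cG$ that fire at $x$;
\item $R(x)$, the number of ordered pairs of distinct overlapping members that are both satisfied by $x$.
\end{itemize}
Let $f^\circ=\one[N\ge1]$. It agrees with $f$ on the band, so $\eps(f)\ge\eps(f^\circ)-\delta$. Below, $\EX_x$ is the expectation over a uniform $x\in\cube$.

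\begin{claim}\label{clm:corr}
For every $\cG$ and every monotone $g\colon\cube\to\{0,1\}$,
\[
\EX_x\big[g\cdot(f^\circ-\tfrac12)\big]\le\EX_x\big[\,|pM-\nu|+pN+2R\,\big].
\]
\end{claim}

\begin{proof}
We use the Stein equation of the Poisson distribution~\cite{Che75}. For integers $n\ge0$, let $\varphi(n)=\int_0^1u^ne^{-\nu u}\,du\in[0,1]$, and let $\varphi(-1)=0$. Integrating the derivative of $u^ne^{-\nu u}$ gives $n\varphi(n-1)-\nu\varphi(n)=e^{-\nu}-\one[n=0]$. Since $e^{-\nu}=1/2$,
\begin{equation}\label{eq:stein}
f^\circ-\tfrac12=N\varphi(N-1)-\nu\varphi(N).
\end{equation}

For $\gamma\in\cG$, let $N_\gamma(x)$ be the number of members that fire at $x$ and do not overlap $\gamma$. Suppose $x$ satisfies $\gamma$. Then $N_\gamma(x)$ equals $N(x)-1$ if $\gamma$ fires at $x$, and equals $N(x)$ otherwise, unless $\gamma$ overlaps another member that $x$ satisfies. There are at most $R(x)$ such exceptional members $\gamma$. Since $0\le\varphi\le1$, at every point $x$ we have
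\begin{align}
N\varphi(N-1)&\le\sum_{\gamma\text{ fires at }x}\varphi(N_\gamma)+R,\label{eq:fire}\\
\sum_{\gamma\text{ satisfied by }x}\varphi(N_\gamma)&\le M\varphi(N)+N+R.\label{eq:sat}
\end{align}

Fix $\gamma\in\cG$, and fix all coordinates outside its set $A$ so that $x_T=1^w$. As $x_A$ varies, $N_\gamma$ is constant, $g$ is increasing, and ``$\gamma$ fires'' is a decreasing event of probability $p$. By Harris's inequality~\cite{Har60}, an increasing and a decreasing function of independent bits have nonpositive covariance. Averaging over the fixed coordinates gives
\begin{equation}\label{eq:harris}
\EX_x\big[g\,\varphi(N_\gamma)\,\one[\gamma\text{ fires at }x]\big]\le p\cdot\EX_x\big[g\,\varphi(N_\gamma)\,\one[x\text{ satisfies }\gamma]\big].
\end{equation}
Applying \eqref{eq:fire}, then \eqref{eq:harris} for each $\gamma$, and then \eqref{eq:sat}, we obtain
\[
\EX_x[g\,N\varphi(N-1)]\le\EX_x[g\,pM\varphi(N)]+\EX_x[pN+2R].
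\]
Subtract $\EX_x[g\,\nu\varphi(N)]$ from both sides and use \eqref{eq:stein}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:half}]
In this proof, $\EX$ applied to $M$, $N$, $R$, or $f^\circ$ is over both $\cG\sim\Dsc$ and $x$. We have $\EX[M]=\nu/p$ and $\EX[N]=\nu$. Because the multiplicities are independent Poisson variables, the expected sum of any quantity over ordered pairs of distinct members of $\cG$ is $\Lambda^2$ times its average over two independent uniform gadgets.

Let $B,B'$ be the sets of two such gadgets, and let $Y=|B\cap B'|$. A uniform point satisfies both gadgets with probability at most $2^{-2w+Y}$. For every fixed $B$,
\[
\EX[2^Y]=\sum_{I\subseteq B}\Pr[I\subseteq B']\le\Big(1+\frac{2w}d\Big)^{2w}\le1+p_0^3.
\]
Since $2^Y\one[Y\ge1]\le2(2^Y-1)$, we get $\EX[R]\le(\nu/p)^2\cdot2p_0^3\le2p$. Gadgets that do not overlap depend on disjoint sets of coordinates, so
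\[
\EX[M(M-1)]\le(\nu/p)^2+2p\qquad\text{and}\qquad\EX[N(N-1)]\le\nu^2+2p.
\]
The first bound gives $\EX[(pM-\nu)^2]\le2p^3+p\nu\le2p$.

For a fixed $x$, the variable $N(x)$ is Poisson. Call its mean $\nu(x)$. Then $\EX_x[\nu(x)]=\nu$, and the second bound says that $\EX_x[\nu(x)^2]\le\nu^2+2p$. Therefore,
\[
\EX[f^\circ]=1-\EX_x[e^{-\nu(x)}]\ge\tfrac12-\EX_x|\nu(x)-\nu|\ge\tfrac12-\sqrt{2p}.
\]
For Boolean $g$, we have $\Pr_x[f^\circ\ne g]=\EX_x[f^\circ]-2\,\EX_x[g\cdot(f^\circ-\frac12)]$. The bound in Claim~\ref{clm:corr} does not depend on $g$, so it applies to the monotone function closest to $f^\circ$. Thus,
\[
\EX_{\Dsc}[\eps(f^\circ)]\ge\tfrac12-\sqrt{2p}-2\big(\sqrt{2p}+p+4p\big)\ge\tfrac12-15\sqrt p\ge\tfrac12-\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under $\Dsc$, the variable $1/2-\eps(f)$ is nonnegative and has mean at most $2\delta$. Hence $\eps(f)\ge1/2-4\delta=\eps_2$ with probability at least $1/2$. Let $s=\lfloor\eps_1\sqrt w/(80\lambda)\rfloor$. Every $(\eps_1,\eps_2)$-tolerant tester makes $\Omega(2^{s/2})$ queries. This is trivial if $s=0$, and otherwise it follows from Lemma~\ref{lem:criterion} with $\eta=1/2$. Since $\lambda$ is a constant and $\sqrt w=\Theta(d^{1/4})$, the theorem follows.
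\end{proof}

\section{General Image Size: Proof of Theorem~\ref{thm:general}}\label{sec:general}

Lemma~\ref{lem:criterion} is stronger for larger $w$. However, $\lambda(x)$ changes by a constant factor every $d/w$ levels, so larger gadgets need narrower bands. A larger image lets us compensate by stacking many bands, as in the lower bound of~\cite[Section~6]{BKR20}. Each band must also be wide enough to contain violations of length about $\sqrt w$. This is the source of the restriction $w=O(d^{2/3})$.

\subsection{Choice of Parameters}

Let $c_0\in(0,1)$ be a constant such that, for each weight in $[d/2,\,d/2+2\sqrt d]$, the fraction of points of that weight is between $c_0/\sqrt d$ and $1/\sqrt d$. Let $c_1=c_0/40$, and set
\[
n=\big\lceil2\eps\sqrt d/c_1\big\rceil,\qquad k=\min\big(r-1,\lfloor n/d^{1/3}\rfloor\big),\qquad L=\lceil n/k\rceil .
\]
Since $\eps\ge d^{-1/6}$, we have $k\ge1$. If the constant $c$ in the theorem is small enough, then
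\[
n\le kL\le2n\le\sqrt d\qquad\text{and}\qquad d^{1/3}\le L\le\max(4n/r,\,4d^{1/3}).
\]
We use $k$ bands of $L$ weights each, starting at weight $\lceil d/2\rceil$. Then $\mu\le kL/\sqrt d=O(\eps)$. Let $w$ be the largest odd integer that is at most $d/(64L)$, and let $h=(w-1)/2$. The bounds on $L$ give $d^{1/3}\le w\le d^{2/3}/64$, as required, and also
\begin{equation}\label{eq:w}
8\sqrt w\le L\qquad\text{and}\qquad\sqrt w=\Omega\big(\min(\rho,d^{1/3})\big).
\end{equation}
Choose $\kappa_j$ so that $\lambda(x)=1$ at the largest weight of band $j$. Decreasing the weight by one multiplies $\lambda(x)$ by $1-w/|x|\ge1-2w/d$. Since $2wL/d\le1/32$, we have $1/2\le\lambda(x)\le1$ in all bands, and we take $\lambda=1$.

\subsection{A Large Matching of Violations}

\begin{lemma}\label{lem:matching}
With the parameters above, $\EX_{\Dsc}[\eps(f)]\ge c_1kL/\sqrt d$.
\end{lemma}

\begin{proof}
For $a<w/2$, the comparable pairs between weights $a$ and $w-a$ in $\{0,1\}^w$ form a regular bipartite graph, which has a perfect matching. Hence there is an injection $\psi$, defined on the strings of weight less than $w/2$, such that $z\preceq\psi(z)$ and $|\psi(z)|=w-|z|$.

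Call $(x,\gamma)$ a \emph{candidate} if $x$ has one of the lowest $\lceil L/2\rceil$ weights of some band $j$, the point $x$ satisfies $\gamma$, and $w/2-2\sqrt w\le|x_A|<w/2$. Its \emph{partner} $y$ is obtained from $x$ by replacing $x_A$ with $\psi(x_A)$. By \eqref{eq:w}, $|y|-|x|\le4\sqrt w\le L/2$, so $y$ is also in band $j$. Consequently, $y$ satisfies every gadget that $x$ satisfies. The gadget $\gamma$ fires at $x$ and does not fire at $y$.

The candidate is \emph{isolated} if $\gamma$ has multiplicity one in $\cG$ and all other gadgets satisfied by $y$ have multiplicity zero. This happens with probability $\kappa_je^{-\lambda(y)}\ge\kappa_j/e$. In that case $f(x)=j$ and $f(y)=j-1$, so $(x,y)$ is a violation. The violations given by different isolated candidates are disjoint. Indeed, either endpoint determines $\gamma$, as the only member of $\cG$ that it satisfies, and then determines the other endpoint through $\psi$. So $2^d\eps(f)$ is at least the number of isolated candidates.

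Fix a point $x$ with one of the lowest $\lceil L/2\rceil$ weights of its band. By Fact~\ref{fact:hyper}(b), at least a third of the $\lambda(x)/\kappa_j$ gadgets satisfied by $x$ form a candidate with $x$. The expected number of these candidates that are isolated is at least $\lambda(x)/(3e)\ge1/(6e)$. Such points $x$ make up at least a $c_0kL/(2\sqrt d)$ fraction of the hypercube, and $12e<40$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We always have $\eps(f)\le\mu\le kL/\sqrt d$. By Lemma~\ref{lem:matching}, with probability at least $c_1/2$ under $\Dsc$,
\[
\eps(f)\ge\frac{c_1kL}{2\sqrt d}\ge\frac{c_1n}{2\sqrt d}\ge\eps .
\]
Apply Lemma~\ref{lem:criterion} with $\eta=c_1/2$ and $\eps_2=\eps$. By \eqref{eq:w} and $\mu=O(\eps)$, its condition on $\eps_1$ holds when $C$ is large enough. The functions take values in $\{0,\dots,k\}\subseteq\{0,\dots,r-1\}$.
\end{proof}

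\begin{proof}[Proof of Corollary~\ref{cor:approx}]
For item 2, apply Theorem~\ref{thm:general} with $\eps=\eps_2$, $r=\lceil d^{1/6}\rceil$, and $s=\Theta(d^{1/3})$.

For item 1, let $\eps=d^{-1/6}$ and $\eps_1=\eps/(2d^{1/3-\tau})$. Suppose the approximation algorithm makes $q$ queries. Run it, stopping it if it exceeds $q$ queries. Also run the tester of~\cite[Lemma~2.1]{PRW22}, which uses $\mathrm{poly}(d)$ queries to distinguish $\eps(f)\le c''\eps/\sqrt{d\log d}$ from $\eps(f)\ge\eps$, for a constant $c''>0$. Reduce both error probabilities to $1/10$ by repetition. Reject if and only if the tester rejects and the estimate is at least $\eps$.

This is an $(\eps_1,\eps)$-tolerant tester. If $\eps(f)<1/d$, the tester of~\cite{PRW22} accepts. If $1/d\le\eps(f)\le\eps_1$, the estimate is at most $\eps/2$. If $\eps(f)\ge\eps$, both conditions for rejection hold. Theorem~\ref{thm:general} with $r=2$ and $s=\lfloor d^\tau/(2C)\rfloor$ now gives $q+\mathrm{poly}(d)\ge2^{\Omega(d^\tau)}$.
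\end{proof}

\section{Our Tolerant Tester: Proof of Theorem~\ref{thm:tester}}\label{sec:tester}

A monotone function with $r$ values is almost unchanged by noise of rate $t\approx\eps/(r\sqrt d)$. Our tester checks that $f$ has this property, and measures the violations that remain after $f$ is smoothed by the noise. In Section~\ref{sec:sound}, we show that these two measurements bound $\eps(f)$ from above. In Section~\ref{sec:complete}, we show that corrupting an $\alpha$ fraction of the values contributes only about $\alpha/\sqrt t$ to them.

The tester only compares values, so in the analysis we assume $f\colon\cube\to[r]$. An \emph{edge} is a pair $(x,y)$ with $x\preceq y$ and $|y|=|x|+1$. We write $x^{(i)}$ for $x$ with its $i$-th bit flipped. Let $\cN_t$ be the distribution on $\cube$ with independent bits, each equal to 1 with probability $t$.

\begin{definition}[Smoothed Violations]\label{def:stat}
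Fix a distribution $\cZ$ on $\cube$, a number $t\in(0,1/2)$, and an integer $J\ge1$. For $v\in\{0,\dots,r\}$, points $x$, and edges $(x,y)$, let
\[
u_v(x)=\Pr_{z\sim\cZ}[f(x\oplus z)>v],\qquad
\ns(x)=\Pr_{z\sim\cZ}[f(x\oplus z)\ne f(x)],\qquad
\omega(x,y)=\max_v\big(u_v(x)-u_v(y)\big).
\]
For $j\in[J]$, let $E_j$ be the set of edges with $2^{-j}<\omega(x,y)\le2^{1-j}$. A point is \emph{$j$-heavy} if its degree in $E_j$ is at least $1/t$. Let $E_j'$ be the set of edges in $E_j$ with no $j$-heavy endpoint.

An edge of $E_j\setminus E'_j$ is \emph{owned} by a $j$-heavy endpoint. An edge of $E_j'$ is owned by the endpoint with the larger degree in $E_j'$. In both cases, ties go to the lower endpoint. Let $\own_j(x)$ be the number of edges of $E_j$ owned by $x$, and let
\[
\phi(x)=\sum_{j=1}^J2^{-j}\sqrt{\own_j(x)} .
\]
\end{definition}

The rule that charges an edge to its endpoint of larger degree, and its analysis by the Cauchy--Schwarz inequality, are taken from~\cite{PRW22}.

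\subsection{A Smoothed Isoperimetric Inequality}\label{sec:sound}

We use the robust isoperimetric inequality of~\cite{BKR20}, which extends the Boolean inequality of~\cite{KMS18,PRW22}. The form below follows from theirs, with half the constant, by coloring an edge red when it is assigned to its lower endpoint and blue otherwise.

\begin{theorem}[{\cite[Theorem~1.2]{BKR20}}]\label{thm:bkr}
There is a constant $C_0\in(0,1]$ such that the following holds for all $F\colon\cube\to\RR$. Assign each edge that is a violation of $F$ to one of its endpoints, and let $a(x)$ be the number of edges assigned to $x$. Then $\EX_x\big[\sqrt{a(x)}\big]\ge C_0\,\eps(F)$.
\end{theorem}

\begin{lemma}\label{lem:sound}
Let $c_2=C_0/24$. For all $f$, $\cZ$, $t$, and $J$,
\[
\EX_x[\phi(x)+3c_2\,\ns(x)]\ge c_2\,\eps(f)-2^{-J}\sqrt d .
\]
\end{lemma}

\begin{proof}
We prove this for an arbitrary choice of an owner for each edge. Let $X=\{x:\ns(x)<1/3\}$. By Markov's inequality, at most a $3\,\EX_x[\ns(x)]$ fraction of points lie outside $X$. Let $G\colon\cube\to[r]$ be a monotone function that minimizes $\sum_{x\in X}|f(x)-G(x)|$. Its level sets will play the role of the subgraphs in the Boolean decomposition of~\cite{BKR20}.

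Let $X^+$ and $X^-$ be the sets of points of $X$ where $f>G$ and $f<G$, respectively. Replace $f(x)$ by $r+1-f(\bar x)$, where $\bar x$ is the complement of $x$, and do the same for $G$. This exchanges the sizes of $X^+$ and $X^-$, and it gives the edge $(\bar y,\bar x)$ the weight $\omega(x,y)$. So we may assume that $|X^+|\ge|X^-|$. Since $f$ and $G$ differ on at least an $\eps(f)$ fraction of points,
\begin{equation}\label{eq:xplus}
|X^+|/2^d\ge\big(\eps(f)-3\,\EX_x[\ns(x)]\big)/2 .
\end{equation}

Let $Y=X\setminus X^+$. We claim that the points $x\in X^+$ can be matched to distinct points $y\in Y$ with $x\preceq y$ and $G(x)=G(y)$. It suffices to check Hall's condition within each level set of $G$. Consider a nonempty $S\subseteq X^+\cap G^{-1}(v)$, and note that $v<r$. Let $U$ be the set of points $y\in G^{-1}(v)$ such that $x\preceq y$ for some $x\in S$. Increasing $G$ by one on $U$ keeps it monotone and changes the objective by $|U\cap Y|-|U\cap X^+|$. By the choice of $G$, we get $|U\cap Y|\ge|U\cap X^+|\ge|S|$, which proves the claim.

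For $\theta\in[1/3,2/3]$, define
\[
F_\theta(x)=2G(x)+\one\big[u_{G(x)}(x)>\theta\big].
\]
We have $u_{G(x)}(x)>2/3$ on $X^+$ and $u_{G(x)}(x)<1/3$ on $Y$. So every matched pair is a violation of $F_\theta$, and $\eps(F_\theta)\ge|X^+|/2^d$.

Suppose an edge $(x,y)$ is a violation of $F_\theta$. Since $G$ is monotone, $G(x)=G(y)=v$ for some $v$, and $u_v(x)>\theta\ge u_v(y)$. Hence $\theta$ is within $\omega(x,y)$ of both $u_{G(x)}(x)$ and $u_{G(y)}(y)$. Assign the edge to its owner if it is in some $E_j$. Otherwise $\omega(x,y)\le2^{-J}$, and we assign it to $x$. The number $a_\theta(x)$ of edges assigned to a point $x$ satisfies
\[
\sqrt{a_\theta(x)}\le\sum_{j=1}^J\one\big[|\theta-u_{G(x)}(x)|\le2^{1-j}\big]\sqrt{\own_j(x)}+\one\big[|\theta-u_{G(x)}(x)|\le2^{-J}\big]\sqrt d .
\]
Average over $x$, apply Theorem~\ref{thm:bkr} to $F_\theta$, and integrate over $\theta\in[1/3,2/3]$. This gives
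\[
\frac{C_0}{3}\cdot\frac{|X^+|}{2^d}\le4\,\EX_x[\phi(x)]+2\cdot2^{-J}\sqrt d .
\]
The lemma now follows from \eqref{eq:xplus}.
\end{proof}

\subsection{Functions That Are Close to Monotone}\label{sec:complete}

Call $\cZ$ \emph{accurate} if $\big|u_v(x)-\Pr_{z\sim\cN_t}[f(x\oplus z)>v]\big|\le2^{-J-2}$ for all $x$ and $v$.

\begin{lemma}\label{lem:complete}
Suppose $\cZ$ is accurate and $\eps(f)\le\alpha$, where $\alpha\in(0,1)$. Let $\ell=\ln(r/\alpha)$. Then
\[
\EX_x[\ns(x)]\le2\alpha+rt\sqrt d+2^{-J}\qquad\text{and}\qquad\EX_x[\phi(x)]\le J(4\ell+16)\,\alpha/\sqrt t .
\]
\end{lemma}

\begin{proof}
Let $g\colon\cube\to[r]$ be a closest monotone function, and let $D$ be the set of points where $f\ne g$. In this proof, $z\sim\cN_t$.

Each function $\one[g>v]$ is monotone and Boolean, so its total influence is at most $\sqrt d$ (see~\cite[Chapter~2]{OD14}). Applying the noise one coordinate at a time shows that it takes different values at a uniform $x$ and at $x\oplus z$ with probability at most $t\sqrt d$. Hence $\Pr_{x,z}[f(x\oplus z)\ne f(x)]\le2\alpha+rt\sqrt d$. Since $1-\ns(x)=u_{f(x)-1}(x)-u_{f(x)}(x)$ and $\cZ$ is accurate, the first bound follows.

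For the second bound, let $\cF$ be the list of the $2r$ sets $D\cap f^{-1}(v)$ and $D\cap g^{-1}(v)$, for $v\in[r]$. For a set $S$, let $P_S(x)=\Pr_z[x\oplus z\in S]$. Then $\sum_{S\in\cF}P_S=2P_D$ and $\EX_x[P_D(x)]\le\alpha$. The function $\one[f>v]-\one[g>v]$ is a combination of the indicators of the sets in $\cF$ with coefficients in $\{-1,0,1\}$. Also, $\Pr_z[g(x\oplus z)>v]$ is monotone in $x$, because $t<1/2$. Since $\cZ$ is accurate, every edge $(x,y)\in E_j$ therefore satisfies
\begin{equation}\label{eq:edge}
2^{-j-1}<\sum_{S\in\cF}|P_S(x)-P_S(y)| .
\end{equation}
Fix $j\in[J]$. We bound the contributions of the $j$-heavy points and of the other points to $\EX_x\big[2^{-j}\sqrt{\own_j(x)}\big]$ separately.

\paragraph{Heavy points.} Let $x$ be $j$-heavy. Let $I$ be the set of directions of its edges in $E_j$, let $\Delta=|I|\ge1/t$, and let $\sigma=\sqrt{\Delta/t}$. Define $\xi_i=\frac{1-t}t-1$ if $z_i=1$, and $\xi_i=\frac t{1-t}-1$ if $z_i=0$. A change of measure gives
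\[
P_S(x^{(i)})-P_S(x)=\EX_z\big[\one[x\oplus z\in S]\,\xi_i\big].
\]
The $\xi_i$ are independent, with mean 0, variance at most $1/t$, and $|\xi_i|\le1/t\le\sigma$. Consider $Z=\sigma^{-1}\sum_{i\in I}\pm\xi_i$, with any fixed signs. Since $e^a\le1+a+a^2$ for $|a|\le1$, we have $\EX[e^Z]\le(1+1/\Delta)^\Delta\le e$. Moreover, $Z\le\ell+e^{Z-\ell-1}$ always holds. Choosing the signs to match those of the differences, we get
\[
\sum_{i\in I}|P_S(x^{(i)})-P_S(x)|=\sigma\,\EX_z\big[\one[x\oplus z\in S]\,Z\big]\le\sigma\big(\ell P_S(x)+e^{-\ell}\big).
\]
Summing over $S\in\cF$ and using \eqref{eq:edge} yields $\Delta2^{-j-1}\le2\sigma(\ell P_D(x)+\alpha)$. That is,
\[
2^{-j}\sqrt\Delta\le4(\ell P_D(x)+\alpha)/\sqrt t .
\]
Since $\own_j(x)\le\Delta$, the heavy points contribute at most $4(\ell+1)\alpha/\sqrt t$.

\paragraph{Other points.} The right-hand side of \eqref{eq:edge} is at most $2P_D(x)+2P_D(y)$. So every edge of $E_j$ has an endpoint in $V=\{x:P_D(x)>2^{-j-3}\}$. By Markov's inequality, $|V|\le2^{j+3}\alpha\cdot2^d$.

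Points that are not $j$-heavy own no edges of $E_j\setminus E_j'$. Let $\deg$ denote the degree in $E'_j$, which is less than $1/t$, and let the sums over $x$ below range over the points with $\deg(x)>0$. Since $V$ covers $E_j'$,
\[
\sum_x\frac{\own_j(x)}{\deg(x)}=\sum_{(x,y)\in E_j'}\frac1{\max(\deg(x),\deg(y))}\le|V|
\qquad\text{and}\qquad
\sum_x\deg(x)=2|E_j'|\le\frac{2|V|}t .
\]
By the Cauchy--Schwarz inequality, $\sum_x\sqrt{\own_j(x)}\le|V|\sqrt{2/t}$. So these points contribute at most $8\sqrt2\,\alpha/\sqrt t\le12\alpha/\sqrt t$. Adding the two contributions and summing over $j$ completes the proof.
\end{proof}

\subsection{The Tester}

\begin{algorithm}[h]
\caption{Tolerant tester for monotonicity}\label{alg:tester}
\begin{algorithmic}[1]
\Require Parameters $d$, $r$, and $\eps$; oracle access to $f\colon\cube\to\RR$ with image size at most $r$.
\State Set $t=\eps/(100r\sqrt d)$ and $J=\lceil\log_2(100\sqrt d/(c_2\eps))\rceil$.
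\State Draw $O(d\cdot4^J)$ independent samples from $\cN_t$, and let $\cZ$ be their empirical distribution.
\State Draw $O(d/\eps^2)$ independent uniform points $x$. For each of them, compute $\phi(x)+3c_2\,\ns(x)$.
\State \textbf{accept} if the average of these values is less than $c_2\eps/2$; otherwise, \textbf{reject}.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tester}]
The tester is Algorithm~\ref{alg:tester}. The values $\phi(x)$ and $\ns(x)$ are determined by $f(x)$ and the values $f(x'\oplus z)$, where $x'$ is within Hamming distance 3 of $x$ and $z$ is in the support of $\cZ$. So the tester is nonadaptive and makes $\mathrm{poly}(d,1/\eps)$ queries.

By Hoeffding's inequality and a union bound over the $2^d$ points and the at most $2^d+1$ distinct functions $\one[f>v]$, the distribution $\cZ$ is accurate with probability at least $9/10$. Let $\Psi=\EX_x[\phi(x)+3c_2\,\ns(x)]$. Since $0\le\phi(x)\le\sqrt d$, the average computed by the tester is within $c_2\eps/5$ of $\Psi$ with probability at least $9/10$. Assume that both events occur.

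If $\eps(f)\ge\eps$, then Lemma~\ref{lem:sound} and the choice of $J$ give $\Psi\ge0.99c_2\eps$, and the tester rejects.

If $\eps(f)\le\eps_1$, apply Lemma~\ref{lem:complete} with $\alpha=\eps_1$. We have $1/\sqrt t=10\rho$, $\ J=O(\log(dr/\eps))$, and $\ell=O(\log(dr/\eps)+\log(1/c))$, where $c$ is the constant in the theorem. For small enough $c$, we get $\EX_x[\phi(x)]\le c_2\eps/10$ and $\EX_x[\ns(x)]\le2\eps_1+\eps/50\le\eps/20$. Then $\Psi\le c_2\eps/4$, and the tester accepts.
\end{proof}

\end{document}
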